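\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\cR{\mathcal{R}}
\def\cD{\mathcal{D}}
\def\cQ{\mathcal{Q}}
\def\cN{\mathcal{N}}
\def\cK{\mathcal{K}}
\def\cE{\mathcal{E}}
\def\sx{\mathsf{x}}
\def\sf{\mathsf{f}}
\def\ep{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\inn{\operatorname{int}}

\begin{document}
\title{\bf Correlation kernel at the edge of a facet\\ for Schur processes and dimer models\\ with arbitrary boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the edge of a facet in the dimer model on a general periodic bipartite planar graph, in an arbitrary region. Under purely macroscopic assumptions, we prove that the correlation kernel near a regular point of the edge has a double integral representation with exponentially small error, and that its scaling limit is the extended Airy kernel. The facet may be frozen or gaseous. As an application, we obtain the Airy line ensemble at the edge of the Schur process with arbitrary fixed initial and final partitions.
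\end{abstract}

\section{Introduction}
The steps that border a facet of a random crystal surface are expected to fluctuate on the scale $N^{1/3}$ over distances $N^{2/3}$, and to converge to the Airy line ensemble \cite{PS,CH}. The first proofs \cite{PS,J03,FS,J05} concern special cases of the Schur process \cite{OR}. Its correlation kernel is a double contour integral, and the Airy kernel comes from a double saddle point.

Imamura and Sasamoto \cite{IS} asked how this behavior depends on the initial and final configurations of the walkers. They found a double integral formula for the Schur process that starts from the empty partition and ends at an arbitrary one. For a final partition with one row, they showed that the limiting kernel changes when the endpoint of the first walker reaches the tangent line of the edge. When both ends are arbitrary, no such formula is known. The same is true of the larger problem of dimers in an arbitrary region, where limit shapes are well understood \cite{CKP,KOS,KO,ADPZ} but the edge has been analyzed only in particular cases.

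For uniform lozenge tilings, the Airy limit is known for trapezoids with one general side \cite{Pe,DM}, and Aggarwal and Huang \cite{AH} proved it for generic simply connected polygons. See \cite{H20} for Brownian bridges, \cite{Ag} for bulk statistics and \cite{H26} for height fluctuations. Periodic weights also produce gaseous facets, which, like those of a crystal at positive temperature, contain fluctuations of their own. The Airy limit at their edge, the rough--smooth boundary, has been proved for the two-periodic Aztec diamond in \cite{CJ,BCJ} and, as a limit of paths, by Chhita, Dauvergne and Finn \cite{CDF}. Exact double integral formulas for further periodic models on special regions are given in \cite{BB,BBG}.

In this paper we show that a double integral formula exists near the edge without any special assumption on the region or on the periodic weights. We deduce the Airy limit at both frozen and gaseous edges. Apart from the regularity of the edge point, we assume only a macroscopic condition which excludes outliers of the kind found in \cite{IS}. For a gaseous facet this is a transversality condition on the limit shape. For a frozen facet it says that the facet is frozen at macroscopic distance from the edge, and we verify it for the Schur process with two arbitrary ends.

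We do not compute the inverse Kasteleyn matrix. Instead we define its amplitude $F(z,\zeta)$ as a flux through two curves, and show that it nearly factorizes. An inequality for monomer correlations due to Jerrum, Sinclair and Vigoda \cite{JSV} bounds the inverse matrix by $e^{\phi(b)-\phi(w)}$ for a single function $\phi$. By planar duality, the best curve for the first variable and the best curve for the second lead to the same minimax value of $\phi$. This gives the factorization up to a power of $N$. The nonnegativity of a variance then controls the remaining factor.

The model and the results are stated in Sec.~\ref{sec2}. The double integral formula is proved in Sec.~\ref{sec3}, and the scaling limit in Sec.~\ref{sec4}. Sec.~\ref{sec5} lists some remaining problems. The estimates on $\phi$ are proved in the appendices.

\section{Correlation function}\label{sec2}
\subsection{Determinant representation}
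Let $G$ be a connected bipartite planar graph with bounded faces and positive edge weights $\nu$. We assume that the graph, its coloring and its weights are $\Z^2$-periodic, with finite quotient. Vertices are identified with their positions. For an edge $e=wb$, with $w$ white and $b$ black, put $\vec e=b-w$.

A fractional matching is a function $\omega\ge0$ on edges with sum $1$ at each vertex. If it is periodic, its \emph{current} is $j(\omega)=\sum_{e\in G/\Z^2}\omega(e)\vec e$. The currents form the Newton polygon $\cN$. We make the usual nondegeneracy assumption: $\cN$ has an interior, and there is a strictly positive periodic fractional matching $\omega_0$.

A \emph{region} is the subgraph $H$ induced by the vertices of finitely many dimers of a perfect matching of $G$. It need not be simply connected. Let $M$ be a random perfect matching of $H$, with probability $\prod_{e\in M}\nu(e)/Z(H)$, and put $p_e=\mathbb P(e\in M)$. Let $K(w,b)$ be a real periodic Kasteleyn matrix of $G$, and $A=K_H^{-1}$ the inverse of its restriction to $H$. For distinct edges $e_i=w_ib_i$ one has \cite{Ke}
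\begin{equation}\label{det}
\mathbb P(e_1,\dots,e_k\in M)=\det\big(T(e_i,e_l)\big)_{i,l=1}^k,\qquad T(e_i,e_l)=K(e_i)A(b_i,w_l).
\end{equation}
By Cramer's rule, $|A(b,w)|\le g(b,w):=Z(H\setminus\{b,w\})/Z(H)$.

For $\ell\in\mathbb C^2$, let $\hat K(\ell)$ be the Kasteleyn matrix of $G/\Z^2$ with entries $K(e)e^{\ell\cdot\vec e}$, and let $P=\det\hat K$. For $B\in\R^2$, let $\mathbb T_B=B+i[0,2\pi]^2$. Denoting averages over $\ell\in\mathbb T_B$ by brackets, put
\[
\cR(B)=\langle\log|P(\ell)|\rangle,\qquad A_B(b,w)=\langle \hat K(\ell)^{-1}_{bw}\,e^{\ell\cdot(b-w)}\rangle .
\]
We use the following results of Kenyon, Okounkov and Sheffield \cite{KOS}. The geometric statements express the fact that $P=0$ is a Harnack curve \cite{Mi}.
\begin{itemize}
\item $\cR$ is convex and $C^1$, and $\cR(B)-\max_{j\in\cN}j\cdot B$ is bounded. For each $B$ there is a translation invariant Gibbs measure $\mu_B$ with current $\nabla\cR(B)$. Its entropy per cell plus $\sum_{e\in G/\Z^2}\mu_B(e)(\log\nu(e)+B\cdot\vec e)$ equals $\cR(B)$.
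\item Call $B$ \emph{liquid} if $P$ has a zero on $\mathbb T_B$ with $(e^{\ell_1},e^{\ell_2})$ nonreal. Then it has exactly two zeros there, simple and conjugate. Near such $B$, the function $\cR$ is smooth with positive definite Hessian, $|A_B(b,w)|\le Ce^{B\cdot(b-w)}$, and $\mu_B$ is given by \eqref{det} with $A=A_B$.
\item Let $O$ be the closure of a component of the set of $B$ for which $P$ has no zero on $\mathbb T_B$. Then $O$ is convex and is a level set $\{\nabla\cR=j_*\}$. On its interior, $A_B=A_*$ and the associated measure $\mu_B=\mu_*$ do not depend on $B$. The curve $\partial O$ has nonzero curvature, and over each of its points lies a single zero of $P$, which is real and simple.
\end{itemize}
We call $O$ a \emph{facet}. It is \emph{gaseous} if it is bounded, in which case $j_*\in\inn\cN$. It is \emph{frozen} if $\mu_*$ is concentrated on one matching $M_*$. By analyticity,
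\begin{equation}\label{decay}
|A_*(b,w)|\le Ce^{B\cdot(b-w)-c|b-w|}\qquad\text{locally uniformly in }B\in\inn O .
\end{equation}
Throughout, $c$ and $C$ are positive constants independent of the large parameter $N$.

\subsection{Double integral formula}
Let $H_N$ be a sequence of regions. Its mean current $N^{-2}\sum_{e=wb}p_e\,\vec e\,\delta_{w/N}$ is, up to a rotation and a constant, the gradient of the rescaled mean height function.

We call $x_0$ a \emph{regular edge point} of the facet $O$ if the following holds in a small disc $\cD$ around $x_0$. The region $H_N$ contains all of $G$ in $N\cD$. Moreover there is a local parametrization $\ell(z)$ of the curve $P=0$, with real $z$ lying over $\partial O$, such that the mean current converges weakly in $\cD$ to $\nabla\cR(\Re\ell(z(x)))$. Here $z(x)$ is either of the two small critical points of
\begin{equation}
\Theta(z;x)=z^3/3+\ell(z)\cdot(x-x_0).
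\end{equation}
The critical points are real on the facet side of the edge and conjugate on the liquid side. This is the generic form of a limit shape at the boundary of the liquid region \cite{KO,ADPZ}; it excludes cusps and turning points.

The tangent line of the edge at $x_0$ consists of two rays issuing from $x_0$. We assume one of the following conditions.
\begin{itemize}
\item[(G)] The facet is gaseous. Each ray runs inside the facet until it meets the edge transversally at another regular edge point. By ``inside the facet'' we mean that, near each point of the open segment, $H_N$ coincides with $G$ and the mean current converges to $j_*$.
\item[(F)] The facet is frozen. For each closed disc $\Delta\subset\cD$ lying strictly on the facet side, $M=M_*$ in $N\Delta$ with probability tending to one.
\end{itemize}
In case (F) we condition on $M=M_*$ in two such discs, one on each ray, which are chosen in Proposition~\ref{pot}. This changes the law of $M$ by $o(1)$ in total variation. In this case $A$ denotes the inverse Kasteleyn matrix of $H_N$ with these dimers deleted.

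We translate so that $x_0=0$. Multiplying $K(e)$ by $e^{\Re\ell(0)\cdot\vec e}$ and changing its signs by a gauge transformation, we arrange that $\ell(0)=0$ and that $\ell(z)$ is real for real $z$. Define linear coordinates $x=(t,y)$ by
\[
\ell(z)\cdot x=-yz+tz^2+O(|x||z|^3),
\]
and orient the plane by them. We call $t$ time and write $B(z)=\Re\ell(z)$.

For an oriented curve $\gamma$ avoiding the vertices, let $K_\gamma(e)$ be $K(e)$ times the algebraic number of crossings of $e$ by $\gamma$. A crossing is positive if the black endpoint is on the left. Let $\psi_z(b)$ and $\psi_z^*(w)$ solve $K\psi_z=0$ and $\psi_z^*K=0$, with $e^{-\ell(z)\cdot b}\psi_z(b)$ and $e^{\ell(z)\cdot w}\psi^*_z(w)$ periodic. We take them holomorphic in $z$ and real for real $z$. The flow $\psi_z^*(w)K(e)\psi_z(b)$ is periodic and divergence free, and its current is a nonzero multiple of $\nabla P(\ell(z))$. We may therefore normalize it so that
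\begin{equation}\label{norm}
\psi_z^*K_\gamma\psi_z=\ell'(z)\cdot v\qquad\text{if $\gamma$ joins a face to its translate by $v\in\Z^2$.}
\end{equation}

\begin{theorem}\label{th1}
Let $x_0=0$ be a regular edge point satisfying (G) or (F). For every small $\rho_1>0$ there are functions $\Phi_N(z)$ and $R_N(z,\zeta)$, holomorphic for $|z|,|\zeta|\le\rho_1$ and real for real arguments, with
\[
\Phi_N(z)\to z^3/3\ \text{ uniformly},\qquad |R_N|\le N^C,
\]
such that, for $|b|,|w|\le cN$,
\begin{multline}\label{main}
A(b,w)=A_*(b,w)-\frac1{(2\pi i)^2}\int_{\Gamma}dz\int_{\Gamma^*}d\zeta\;
\psi_z(b)\psi^*_\zeta(w)\,e^{N(\Phi_N(z)-\Phi_N(\zeta))}\\
\times\Big(\frac1{z-\zeta}+R_N(z,\zeta)\Big)+O(e^{-cN}).
\end{multline}
The contours $\Gamma$ and $\Gamma^*$ are oriented upwards and consist of the segments joining $0$ to $\rho_1e^{\pm\pi i/3}$ and to $\rho_1e^{\pm2\pi i/3}$, respectively.
\end{theorem}

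\subsection{Edge scaling limit}
Put $\Theta_N(z;x)=\Phi_N(z)+\ell(z)\cdot x$. For small real $a$, let $\sx_N(a)$ be the solution of the linear equations $\partial_z\Theta_N(a;x)=\partial_z^2\Theta_N(a;x)=0$. This deterministic analytic arc converges, with all its derivatives, to the edge of the limit shape. A centering that depends on $N$ is unavoidable, because our assumptions allow $H_N$ to be translated by $o(N)$.

Fix any real sequence $a_N\to0$, and define the scaled coordinates of a vertex $v$ by
\[
\tau(v)=\tfrac12N^{-2/3}\ell''(a_N)\cdot(v-N\sx_N(a_N)),\qquad
\xi(v)=-N^{-1/3}\ell'(a_N)\cdot(v-N\sx_N(a_N)).
\]
Let $\mathcal L_i(\tau)=\mathcal A_i(\tau)-\tau^2$, $i\ge1$, be the parabolic Airy line ensemble. Its correlation kernel, a form of the extended Airy kernel, is $\cK=\tilde\cK-\mathcal H$, where
\begin{align*}
\tilde\cK(\tau,\xi;\tau',\xi')&=\frac1{(2\pi i)^2}\iint\frac{e^{u^3/3+\tau u^2-\xi u}}{e^{v^3/3+\tau'v^2-\xi'v}}\frac{du\,dv}{u-v},\\
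\mathcal H(\tau,\xi;\tau',\xi')&=\mathbf 1_{\tau>\tau'}\frac{e^{-(\xi-\xi')^2/4(\tau-\tau')}}{\sqrt{4\pi(\tau-\tau')}}.
\end{align*}
The contours are $\Gamma$ and $\Gamma^*$ extended to infinity.

\begin{theorem}\label{th2}
Let $x_0$ be a regular edge point satisfying (G) or (F).

(i) Let the scaled coordinates $(\tau,\xi)$ of $b$ and $(\tau',\xi')$ of $w$ be bounded. Then, uniformly,
\begin{equation}\label{lim}
N^{1/3}e^{-\ell(a_N)\cdot(b-w)}(A_*-A)(b,w)=\psi_0(b)\psi_0^*(w)\,\tilde\cK(\tau,\xi;\tau',\xi')+o(1).
\end{equation}
If $|\tau-\tau'|$ is bounded below, the same holds with $A_*$ in place of $A_*-A$ and $\mathcal H$ in place of $\tilde\cK$.

(ii) Jointly for finitely many $f\in C_c(\R^2)$, we have the convergence in law
\begin{equation}\label{cur}
\sum_{e=wb}\big(\mathbf 1_{e\in M}-\mu_*(e)\big)f(\tau(w),\xi(w))\big(\tau(w)-\tau(b)\big)\ \longrightarrow\ \sum_{i\ge1}\int f(\tau,\mathcal L_i(\tau))\,d\tau .
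\end{equation}
\end{theorem}
The left side of \eqref{cur} is the integral of $f\,d\tau$ along the level lines of the height function, measured relative to the facet. The small loops in a gaseous facet do not contribute to the limit.

We now return to the Schur process. Let $\alpha_n\in(0,1)$ be periodic in $n$. Fix partitions $\lambda^{(0)}$ and $\lambda^{(4N)}$ with $O(N)$ rows and columns, and give the intermediate partitions the weight
\begin{equation}\label{schur}
\prod_{n=1}^{2N}s_{\lambda^{(2n-1)}/\lambda^{(2n-2)}}(\alpha_{2n-1})\,s_{\lambda^{(2n-1)}/\lambda^{(2n)}}(\alpha_{2n}).
\end{equation}
The walkers $X_i(n)=\lambda^{(n)}_i-i+1$ form a dimer model on the hexagonal lattice, and the state without walkers is a frozen facet (see Sec.~\ref{sec43}). We assume that the mean current converges in the whole strip, which is always true along a subsequence.

\begin{theorem}\label{th3}
Let $x_0$ be a regular edge point of the empty facet, at time $n=t_0N$ with $0<t_0<4$, and let $L$ be the tangent line there. Suppose that the support of the limiting density of walkers lies below $L$ and meets it only at $x_0$. Suppose also that the two rescaled endpoints of $X_1$ converge to points strictly below $L$. Then there are constants $C_1,C_2>0$ and deterministic affine functions $l_N$ such that, with $n=2\lfloor(t_0N+C_1N^{2/3}\tau)/2\rfloor$,
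\[
\frac{X_i(n)-l_N(n)}{C_2N^{1/3}}\longrightarrow\mathcal L_i(\tau)
\]
in the sense of finite dimensional distributions in $(i,\tau)$.
\end{theorem}
The condition on the endpoints cannot be dropped. Theorem 2.2 of \cite{IS} gives a different limit when $\lambda^{(0)}$ is empty and $\lambda^{(4N)}$ is a single row ending on $L$.

\section{Integral representation for the correlation kernel}\label{sec3}
In this section we prove Theorem~\ref{th1}. A quantity has \emph{exponent at most $s$} if its modulus is at most $e^{Ns+o(N)}$. Sets and curves in the $x$-plane are identified with lattice approximations of their dilations by $N$. Exchanging the colors and replacing $(t,z)$ by $(-t,-z)$ turns each statement below into a \emph{mirror} statement, in which $\Theta$, $S$ and $\phi$ change sign.

\subsection{Geometry and fluxes}
Let $z_\pm(x)$ be the two critical points. The functions $\eta=(z_+-z_-)^2/4$ and $S=\frac12(\Theta(z_+;x)+\Theta(z_-;x))$ are real analytic in $x$, and $\nabla S=\frac12(\ell(z_+)+\ell(z_-))$. Weierstrass preparation gives $z_++z_-=-2t+O(|x|^2)$ and $z_+z_-=-y(1+O(|x|))$. Hence
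\begin{equation}\label{S}
\eta=y+t^2+O(|t|^3+|y||x|),\qquad S=ty+\tfrac23t^3+O(t^4+|y||x|^2).
\end{equation}
The liquid side is $\eta<0$. On the facet side $\eta>0$ we have $\nabla S\in\inn O$. On both sides the limiting current is $\nabla\cR(\nabla S)$. We write $S_N(v)=NS(v/N)$.

For real $a$, let $\Theta_a$ be the affine function $\Theta(a;\cdot)$. The line $L_a=\{\partial_z\Theta(a;x)=0\}$ touches the edge at a point $\sx(a)\approx(-a,-a^2)$, which divides it into a past ray and a future ray. The scalar product with the future direction of $L_a$ is minimized over $O$ at $\ell(a)$. Therefore
\begin{equation}\label{mono}
\text{if $\nabla\Sigma\in O$, then $\Sigma-\Theta_a$ is nondecreasing in time along $L_a$.}
\end{equation}
In particular $\Theta_a\le S$ on the future ray. We also have $S\le\Theta_a$ on the part of the edge after $\sx(a)$, because $(\Theta_a-S)(\sx(a'))\approx(a-a')^3/3$.

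The flow $\psi_z^*(w)K(e)\psi_\zeta(b)$ is divergence free. Fix $v\in\Z^2$ with $\ell'(0)\cdot v\ne0$. For a face $\sf$, let $\Omega(\sf;z,\zeta)$ be the flux of this flow through a curve from $\sf$ to $\sf+v$, divided by $e^{(\ell(\zeta)-\ell(z))\cdot v}-1$. Then $\psi_z^*K_\gamma\psi_\zeta$ is the increment of $\Omega$ along $\gamma$. By \eqref{norm}, $(\zeta-z)\Omega$ is holomorphic, equals $1$ at $z=\zeta$, and is bounded by $Ce^{(B(\zeta)-B(z))\cdot\sf}$.

For small $z$ with $\Im z>0$ we have the familiar formula
\begin{equation}\label{AB}
A_*(b,w)-A_{B(z)}(b,w)=\frac1{2\pi i}\int_{\bar z}^z\psi_u(b)\psi_u^*(w)\,du .
\end{equation}
To see it, choose a positively oriented basis of $\Z^2$ with $\ell_2'(0)<0$, and increase $B_1$ until $B$ enters $O$. The residue of $\hat K^{-1}e^{\ell\cdot(b-w)}$ in $\ell_1$ is $\psi\psi^*/J_1$, where $J$ is the current of $\psi^*K\psi$. By \eqref{norm}, $J_1=-\ell_2'$, which gives \eqref{AB}.

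For $v$ in the forward cone $|y|\le t$ and small $a$ and $s\ge0$, we have $\partial_sB(a+is)\cdot v\le-cs|v|$. Subtracting \eqref{AB} at $z$ and at $z+ic$ therefore gives
\begin{equation}\label{half}
|A_{B(z)}(b,w)|\le C(1+|b-w|)^{-1/2}e^{B(z)\cdot(b-w)}
\end{equation}
when $b-w$ is in this cone. This includes real $z$, with $A_{B(z)}=A_*$. Outside the cone, \eqref{decay} gives $|A_*(b,w)|\le Ce^{-c|b-w|}$.

\subsection{A bound on the inverse matrix}
A \emph{potential} on a set of vertices of $H$ is a real function $\phi$ such that, within this set,
\begin{equation}\label{defpot}
g(b,w)\le e^{\phi(b)-\phi(w)}\ \text{ for all }b,w,\qquad \nu(e)\le e^{\phi(w)-\phi(b)}\ \text{ for all edges }e=wb .
\end{equation}
Potentials on all of $H$ always exist (Appendix A). In case (F), the function $g$ and the potentials refer to $H_N$ before the conditioning. In both cases we then have $|A|\le2g$ for large $N$. The following proposition is proved in Appendix B.

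\begin{proposition}\label{pot}
Let $\phi_N$ be a potential on $H_N$. After adding a constant to $\phi_N$ and shrinking $\cD$, the following statements and their mirror statements hold.

(a) $|\phi_N-S_N|\le CN\max(\eta,0)+o(N)$ on $\cD$.

(b) There is a disc $\Delta$ centered on the open past ray of $L_0$ with the following property. For small $a$, we have $\phi_N/N\le\Theta_a+o(1)$ on the past ray of $L_a$, from $\sx(a)$ up to and through $\Delta$. In case (G), $\phi_N\le-cN$ on $\Delta$. In case (F), $\Delta$ is a disc to which (F) applies.

(c) Let $\tilde\phi$ be a potential near a point of $\cD$ with $\eta<0$, and suppose that $\tilde\phi-S_N=o(N)$. For every $\ep>0$ there is a neighborhood of this point on which, for large $N$,
\begin{equation}\label{lip}
|(\tilde\phi-S_N)(v)-(\tilde\phi-S_N)(v')|\le\ep|v-v'|+C_\ep .
\end{equation}

(d) In case (F), $|K_U^{-1}(b,w)|\le C_Be^{B\cdot(b-w)}$ for every $B\in O$ and every finite union $U$ of dimers of $M_*$.
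\end{proposition}

We first remove the loss in (a) on the facet side. This is the only step of Sec.~\ref{sec3} that uses (G) or (F).

\begin{lemma}\label{coarse}
Uniformly for $b/N$ and $w/N$ in a neighborhood of $0$,
\[
|A(b,w)|\le e^{S_N(b)-S_N(w)+o(N)}.
\]
If moreover $\eta\ge\delta>0$ at $b/N$ or at $w/N$, then $|A(b,w)|\le C_\delta\, e^{S_N(b)-S_N(w)-c_\delta|b-w|}$.
\end{lemma}

\begin{proof}
Let $b/N\to x$ and $w/N\to x'$. If $\eta\le0$ at both points, the first bound follows from (a). Otherwise, by symmetry, let $\eta(x)>0$. Then $x$ lies on the future ray of some $L_a$.

Fix a small $\ep>0$ and assume $|x|,|x'|\ll\ep^3$. Let $U$ be the set bounded by the past ray of $L_a$, the edge from $\sx(a)$ to $\sx(-\ep)$, the past ray of $L_{-\ep}$, and a short segment inside $\Delta$. It contains $x$ in its interior. In case (G) put $G_U=A_*$. In case (F), take for $U$ the corresponding union of undeleted dimers of $M_*$, and put $G_U=K_U^{-1}$. In both cases $KA=I$ gives
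\begin{equation}\label{green}
A(b,w)=G_U(b,w)\mathbf 1_{w\in U}+\sum_{w_1b_1\text{ crossing }\partial U}\pm\, G_U(b,w_1)K(w_1,b_1)A(b_1,w).
\end{equation}
If $w_1/N\to x_1$, then by \eqref{decay} or (d) the exponent of $G_U(b,w_1)$ is at most $B\cdot(x-x_1)$ for every $B\in O$. We claim that
\begin{align}
&G_U(b,w_1)e^{\phi_N(b_1)}\text{ has exponent at most $S(x)$, for the edges in \eqref{green}};\label{c1}\\
&G_U(b,w_1)\text{ has exponent at most $S(x)-S(x_1)$, for $x_1\in U\cap\cD$.}\label{c2}
\end{align}

For \eqref{c1}, note that $\phi_N/N\le\Theta_a+o(1)$ on the first two parts of $\partial U$. There $B=\ell(a)$ gives the exponent $\Theta_a(x)\le S(x)$. On the third part, $B=\ell(-\ep)$ gives $\Theta_{-\ep}(x)\le-\ep^3/4\le S(x)$. On the last part, $B=0$ gives $-c\le S(x)$ in case (G), and there are no edges in case (F).

For \eqref{c2}, suppose first that $\eta\ge0$ on the segment $[x_1,x]$. Then we take for $B$ the average of $\nabla S$ over it. Otherwise the segment contains a chord of the edge, so it is nearly parallel to the $t$-axis. If $x_1$ were earlier than $x$, it would lie below $L_a$, and hence, being in $U$, later than $\sx(a)$. The segment would then have a larger slope than $L_a$, and so a larger slope than the edge below it, and it could not enter the liquid side. Thus $x_1$ is later than $x$. Now the point $B\in O$ given by $B\cdot x=ct$ proves \eqref{c2}, since $\nabla S$ is small.

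If $\eta(x')\le0$, the first bound follows from \eqref{green}--\eqref{c2} and (a). If $\eta(x')>0$, we expand each $A(b_1,w)$ by the mirror form of \eqref{green}, with a set $U^*$. The terms with two boundary edges are bounded by \eqref{c1} and its mirror form. The terms $G_U(b,w_1)K(w_1,b_1)G_{U^*}(b_1,w)$ have $x_1\in U\cap U^*\subset\cD$, and are bounded by \eqref{c2} and its mirror form.

For the second bound, say $\eta(x)\ge\delta$. Apply \eqref{green} with $G_U=A_*$ to a disc around $x$ of small fixed radius, and use \eqref{decay} with $B=\nabla S(x)$ together with the first bound.
\end{proof}

\begin{lemma}\label{fine}
In a neighborhood of $0$ there are functions $\tilde\phi=S_N+o(N)$ such that
\begin{equation}\label{tphi}
|A(b,w)|\le Ne^{\tilde\phi(b)-\tilde\phi(w)}\ \text{ for all }b,w,\qquad \tilde\phi(b)\le\tilde\phi(w)+C\ \text{ for all edges }wb,
\end{equation}
and such that the conclusion \eqref{lip} holds near every point with $\eta\ne0$.
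\end{lemma}

\begin{proof}
Consider chains of vertices made of the following steps. A step $b\to w$ along an edge has weight $\log\nu(wb)$. A step $w\to b$, for any pair, has weight $\log g(b,w)$ if both vertices have $\eta<0$, and $\log(|A(b,w)|/N)$ otherwise. The weight of a chain is at most the increment of $\phi_N$ along it. Its \emph{reduced weight} is its weight minus the increment of $S_N$.

Define $\tilde\phi(v)-S_N(v)\ge0$ as the largest reduced weight of a chain, possibly empty, that ends at $v$. Then \eqref{tphi} holds, and $\tilde\phi$ is a potential on the liquid side.

Fix $\delta>0$. By (a), the part of a chain between its first and last visits to $\{\eta\le\delta\}$ has reduced weight at most $C\delta N+o(N)$. In the other parts, the steps $b\to w$ have reduced weight at most $C$. They alternate with steps $w\to b$, whose reduced weight is at most $-c_\delta|b-w|-\frac12\log N$ by Lemma~\ref{coarse}. Each of these parts therefore has reduced weight at most $C$ minus $c_\delta$ times its length. As $\delta$ is arbitrary, $\tilde\phi-S_N=o(N)$.

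It follows that a chain which visits $\{\eta\le\delta\}$ and ends in $\{\eta\ge2\delta\}$ has negative reduced weight. So $0\le\tilde\phi-S_N\le C$ on $\{\eta\ge2\delta\}$. On the liquid side, \eqref{lip} is given by (c).
\end{proof}

\subsection{The amplitude}
Fix a small $\rho>0$, and then $r\ll\rho^2$ so that the two lemmas hold near the square $\cQ=[-r,r]^2$ in the coordinates $(t,y)$. Mark on its boundary, in counterclockwise order, the points
\[
v_1=(-r,0),\qquad v_2^*=(-r,-r),\qquad v_2=(r,-r),\qquad v_1^*=(r,0),
\]
and represent them by faces. By \eqref{S}, $S<0$ on the segments $(0,v_i]$ and $S>0$ on the segments $(0,v_i^*]$.

Let $\gamma$ be a curve in $\cQ$ from $v_1$ to $v_2$, and $\gamma^*$ a curve from $v_2^*$ to $v_1^*$, each avoiding neighborhoods of the endpoints of the other. Close $\gamma$ by a fixed arc outside $\cQ$ that passes around $v_1^*$, and let $n_\gamma$ be the winding number of the resulting loop. Define
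\begin{equation}\label{F}
F(z,\zeta)=\big[\Omega(v_1^*;z,\zeta)-\psi_z^*\,n_\gamma K_{\gamma^*}\psi_\zeta\big]-\psi_z^*K_\gamma AK_{\gamma^*}\psi_\zeta .
\end{equation}

This does not depend on the curves. Indeed, a loop with winding number $n$ has $K_{\rm loop}=Kn-nK$. Adding it to $\gamma$ leaves $F$ unchanged, because $\psi_z^*(Kn-nK)A=-\psi_z^*n$. Adding it to $\gamma^*$ changes $F$ by
\[
-\psi_z^*(n_\gamma K+K_\gamma)n\psi_\zeta=-\psi_z^*Kn_\gamma n\psi_\zeta=0,
\]
since $n$ vanishes near the closing arc.

In the bracket in \eqref{F}, replace $n_\gamma(w)$ by the value of $n_\gamma$ at the point where $\gamma^*$ crosses the edge $wb$. The sum then telescopes. Thus the bracket consists of terms of two kinds:
\begin{itemize}
\item[(B1)] a term $\pm\Omega$ for each intersection of $\gamma$ and $\gamma^*$, the signs adding up to $1$;
\item[(B2)] a term $\pm\psi_z^*(w)K(wb)\psi_\zeta(b)$ each time both curves cross an edge $wb$, with $\gamma$ closer to $w$.
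\end{itemize}
Hence $E(z,\zeta)=(\zeta-z)F(z,\zeta)$ is holomorphic, real for real arguments, and satisfies $E(z,z)=1$. By Lemma~\ref{coarse}, its exponent is at most
\begin{equation}\label{crude}
\max_{x\in\gamma}\big(S(x)-B(z)\cdot x\big)-\min_{x\in\gamma^*}\big(S(x)-B(\zeta)\cdot x\big).
\end{equation}

\begin{lemma}\label{inv}
For every $\rho_1\in(0,\rho)$ there is $c>0$ such that, for $|b|,|w|\le cN$,
\[
A(b,w)=A_*(b,w)+\frac1{(2\pi i)^2}\int_\Gamma dz\int_{\Gamma^*}d\zeta\;\psi_z(b)F(z,\zeta)\psi_\zeta^*(w)+O(e^{-cN}).
\]
\end{lemma}

\begin{proof}
We compute exponents for bounded $b$ and $w$; moving these by $cN$ changes all our bounds on exponents by $O(c)$. Let $\gamma$ and $\gamma^*$ be the straight chords, and let $U$ and $U^*$ be the parts of $\cQ$ above them. Applying $K_{\partial U}=K\mathbf 1_U-\mathbf 1_UK$ and the same identity for $U^*$, we find, at the entry $(b,w)$,
\begin{equation}\label{two}
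A-A_*=A_*K_{\partial U}\mathbf 1_{U^*}A_*-A_*K_{\partial U}AK_{\partial U^*}A_* .
\end{equation}
The first term is exponentially small by \eqref{decay}.

In the second term we use Lemma~\ref{coarse}. For $w_1/N\to x\in\partial U$, the exponent of $A_*(b,w_1)e^{NS(x)}$ is at most $S(x)-B\cdot x$ for every $B\in O$.
\begin{itemize}
\item Off $\gamma$, it is at most $-\frac23r^3+O(r^4)$. Take $B=0$ on the left side, and $B$ with $B\cdot x\ge cr$ on the top and right sides.
\item On $\gamma$, where $t=-r-2y$, take $B=\ell(r)$. The exponent is at most $-2y^2+\frac13r^3+O(r^2|y|+r^4)\le\frac13r^3+O(r^4)$.
\item On $\gamma$, with $A_*$ replaced by $A_{B(z_0)}$ and $z_0=\rho e^{\pi i/3}$, the exponent is at most $S(x)-B(z_0)\cdot x\le-cr\rho^2$.
\end{itemize}
The mirror bounds hold on $\partial U^*$, with $\zeta_0=\rho e^{2\pi i/3}$. Since $\frac13<\frac23$, the right side of \eqref{two} equals
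\[
-(A_*-A_{B(z_0)})K_\gamma AK_{\gamma^*}(A_*-A_{B(\zeta_0)})+O(e^{-cN}).
\]
By \eqref{AB}, this is the double integral of the last term of \eqref{F} over the segments $[\bar z_0,z_0]$ and $[\bar\zeta_0,\zeta_0]$. The chords meet at $x_\times=(0,-r/2)$, and $(B(\zeta)-B(z))\cdot x_\times\le-cr\rho$ on these segments. So the bracket in \eqref{F} can be added with an exponentially small error.

Now deform the segments to wedges with vertex $0$. For $z\ne0$ on the first wedge, $B(z)\cdot v_i>0$ for $i=1,2$. Hence $S-B(z)\cdot x\le0$ on the broken line $[v_1,0]\cup[0,v_2]$. If $|z|\ge\rho_1$, cutting the corner at $0$ by a short chord makes the maximum at most $-c$. By \eqref{crude} and the mirror statements, the parts of the wedges with $|z|\ge\rho_1$ or $|\zeta|\ge\rho_1$ contribute $O(e^{-cN})$.
\end{proof}

\subsection{Factorization of the amplitude}
The next lemma improves the error $e^{o(N)}$ in \eqref{crude} to a power of $N$.

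\begin{lemma}\label{minimax}
On a disc around $0$ there are real functions $V_N$, with $V_N(z)/N\to\Re z^3/3$ uniformly, such that
\begin{equation}\label{VV}
|E(z,\zeta)|\le N^Ce^{V_N(z)-V_N(\zeta)} .
\end{equation}
\end{lemma}

\begin{proof}
Triangulate the plane by placing a node in each face of $G$ and joining it to the vertices of that face. Give this node the value of $\tilde\phi$ at any one of these vertices. Put $u_z(v)=\tilde\phi(v)-B(z)\cdot v$. Let $V_N(z)$ be the minimum, over paths of the triangulation from $v_1$ to $v_2$ in $\cQ$, of the maximum of $u_z$ on the path.

The function $S$ has a nondegenerate saddle at $0$, joined to $v_1,v_2$ through $\{S<0\}$ and to $v_1^*,v_2^*$ through $\{S>0\}$. By the Morse lemma, for small $z$ the ratio $V_N(z)/N$ converges uniformly to the critical value of $S-B(z)\cdot x$. The critical point is the point $x$ at which $\{z_+,z_-\}=\{z,\bar z\}$, so this value is $\Re z^3/3$.

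There is no path from $v_1$ to $v_2$ on which $u_\zeta<V_N(\zeta)$. By duality in a triangulated disc, the two arcs of $\partial\cQ$ between $v_1$ and $v_2$ are joined by a path on which $u_\zeta\ge V_N(\zeta)$. We extend this path along $\partial\cQ$ to $v_1^*$ and $v_2^*$.

By \eqref{S}, $S$ has exactly four zeros on $\partial\cQ$, and they are simple. They are at $(\pm r,-\frac23r^2+O(r^3))$ and $(O(r^2),\pm r)$, and $\eta\ne0$ at all four. By \eqref{lip}, $u_\zeta$ is monotone along $\partial\cQ$ near each of them, up to a bounded error. On the rest of $\partial\cQ$, the function $u_\zeta-V_N(\zeta)$ has the sign of $S$ when $\zeta$ is small. We thus obtain a simple path from $v_2^*$ to $v_1^*$ on which $u_\zeta\ge V_N(\zeta)-C$. Call it the high path, and call an optimal simple path for $V_N(z)$ the low path.

Push the two paths slightly off the vertices, and use them as $\gamma^*$ and $\gamma$ in \eqref{F}. Each curve crosses only edges incident to vertices of its path. By the second inequality in \eqref{tphi}, the black endpoint of an edge crossed by $\gamma$ has $u_z\le V_N(z)+C$. Likewise, the white endpoint of an edge crossed by $\gamma^*$ has $u_\zeta\ge V_N(\zeta)-C$. The first inequality in \eqref{tphi} now bounds the last term of \eqref{F} as required.

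A term (B1) or (B2) occurs only near a node $v$ of the low path and a node $v'$ of the high path such that either $v=v'$, or $v$ is a white neighbor of the black vertex $v'$. In both cases $\tilde\phi(v')\le\tilde\phi(v)+C$. Hence $(B(\zeta)-B(z))\cdot v\le V_N(z)-V_N(\zeta)+C$, which bounds these terms too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Let $\rho_1$ be so small that Lemma~\ref{minimax} holds for $|z|\le4\rho_1$. Let $h$ and $h^*$ be the Poisson integrals, in this disc, of $\log|E(z,0)|$ and $\log|E(0,z)|$. These two functions are subharmonic and vanish at $0$, so $h(0),h^*(0)\ge0$. By \eqref{VV},
\[
h+h^*\le C\log N,\qquad h\le N\Re z^3/3+o(N).
\]
Harnack's inequality gives $h+h^*=O(\log N)$ and $h=N\Re z^3/3+o(N)$ for $|z|\le3\rho_1$.

Again by \eqref{VV}, $|E(0,z)E(z,\zeta)E(\zeta,0)|\le N^C$. Take Poisson integrals of the logarithm in both variables. As $\log|E|$ is subharmonic in each variable, we get, for $|z|,|\zeta|\le3\rho_1$,
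\[
\log|E(z,\zeta)|\le C\log N-h^*(z)-h(\zeta)\le C'\log N+h(z)-h(\zeta).
\]
Let $N\Phi_N$ be the holomorphic function with real part $h$ that is real on the real axis. Then $Ee^{-N(\Phi_N(z)-\Phi_N(\zeta))}$ is bounded by $N^C$ and equals $1$ on the diagonal. It can therefore be written as $1+(z-\zeta)R_N$, with $|R_N|\le N^C$ for $|z|,|\zeta|\le\rho_1$. Substitution into Lemma~\ref{inv} gives \eqref{main}.
\end{proof}

\section{Asymptotic analysis}\label{sec4}
Let $\Gamma_a$ and $\Gamma_a^*$ be the wedges with the same endpoints as $\Gamma$ and $\Gamma^*$ and with vertex at a real point $a=o(1)$. If $b=N\sx_N(a)+O(1)$, Taylor's formula gives
\begin{equation}\label{desc}
N\Re\big(\Theta_N(z;b/N)-\Theta_N(a;b/N)\big)\le C-cN|z-a|^3\qquad(z\in\Gamma_a),
\end{equation}
and the mirror bound holds on $\Gamma_a^*$.

\subsection{The remainder}
\begin{lemma}\label{rem}
Let $m_N$ be the maximum of $|R_N(z,\zeta)|$ over $|z-a_N|,|\zeta-a_N|\le2N^{-1/6}$. Then $m_N\le N^{3/10}$ for large $N$.
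\end{lemma}

\begin{proof}
Suppose that this fails along a subsequence. Since $|R_N|\le N^C$ on a fixed bidisc, $R_N$ differs by $O(1)$ on the small bidisc from a Taylor polynomial of bounded degree. Along a further subsequence,
\[
R_N(a_N+N^{-1/6}s,\ a_N+N^{-1/6}s')/m_N\longrightarrow R(s,s'),
\]
where $R$ is a nonzero real polynomial.

By \eqref{norm} there is an edge $e=wb$ with $q:=\psi_0^*(w)K(e)\psi_0(b)\neq0$. For $1\le i\le n=\lfloor N^{5/6}\rfloor$, put $\alpha_i=a_N+i/N$, and let $e_i=w_ib_i$ be a translate of $e$ nearest to $N\sx_N(\alpha_i)$. Conjugate the matrix $T(e_i,e_k)$ by the diagonal matrix with entries $e^{N\Theta_N(\alpha_i;b_i/N)}$. Write the result as $T^0+T^1$, where $T^1$ is the contribution of $R_N$ and of the error term in \eqref{main}. Using the contours $\Gamma_{\alpha_i}$, $\Gamma^*_{\alpha_k}$ and \eqref{desc}, we find, uniformly in $i$ and $k$,
\begin{equation}\label{T1}
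T^1_{ik}=-q\,{\rm Ai}(0)^2N^{-2/3}m_N\big(R(i/n,k/n)+o(1)\big).
\end{equation}

Next we show that
\begin{equation}\label{T0}
|T^0_{ik}|\le C(1+|i-k|)^{-1/2}.
\end{equation}
The same two contours are either disjoint, or touch at their vertices, or cross transversally. By \eqref{desc}, the integral with $1/(z-\zeta)$ over them is at most $C\min(N^{-1/3},N^{1/3}/|i-k|)$, which satisfies \eqref{T0}. If $i\ge k$, the remaining term is $A_*(b_i,w_k)$. It is $O(e^{-c|i-k|})$, also after the conjugation, because $b_i-w_k$ points backward in time. If $i<k$, the contours cross at two points $z_c,\bar z_c$. By \eqref{AB}, the residue at $z=\zeta$ turns $A_*$ into $A_{B(z_c)}$. Then \eqref{half}, together with \eqref{desc} and its mirror form at $z_c$, gives \eqref{T0}.

Let $f$ be a real continuous function on $[0,1]$. By \eqref{det},
\[
0\le{\rm Var}\sum_if(i/n)\mathbf 1_{e_i\in M}\le Cn-\sum_{i,k}f(i/n)f(k/n)\,T(e_i,e_k)T(e_k,e_i).
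\]
The squared Hilbert--Schmidt norm of $T^0$ is $O(n\log n)$. This is negligible compared with $(nN^{-2/3}m_N)^2\ge cN^{14/15}$. Dividing by the latter quantity and using \eqref{T1}, we get
\[
\iint f(s)f(s')R(s,s')R(s',s)\,ds\,ds'\le0 .
\]
So the kernel $-R(s,s')R(s',s)$ is positive semidefinite. Its diagonal $-R(s,s)^2$ is nonpositive, so the kernel vanishes. Then $R=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{th2}}
In \eqref{main}, move the vertices of both contours to $a_N$, and substitute $z=a_N+N^{-1/3}u$ and $\zeta=a_N+N^{-1/3}v$. Then
\[
N\big(\Theta_N(z;b/N)-\Theta_N(a_N;b/N)\big)=u^3/3+\tau u^2-\xi u+o(1)
\]
for bounded $u$, and the real part is at most $C-c|u|^3$ on the whole contour. The mirror statements hold for $v$. The parts with $|u|\ge N^{1/6}$ or $|v|\ge N^{1/6}$ are smaller than any power of $N$. On the rest, Lemma~\ref{rem} shows that $R_N$ contributes $O(N^{3/10-2/3})=o(N^{-1/3})$. Dominated convergence gives \eqref{lim}.

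For $\tau>\tau'$, the statement on $A_*$ follows from \eqref{AB} with $z=a_N+ic$ and Laplace's method. For $\tau<\tau'$, it follows from the exponential decay outside the forward cone. This proves (i).

For (ii) it suffices, by linearity, to treat one function $f$. Let $\theta$ be the diagonal matrix with entries $\theta_e=f(\tau(w),\xi(w))(\tau(w)-\tau(b))$. They are $O(N^{-2/3})$ and are supported on $O(N)$ edges. By \eqref{det},
\[
\mathbb E\,e^{\lambda\sum_{e\in M}\theta_e}=\det\big(I+(e^{\lambda\theta}-I)T\big).
\]
The $k$th cumulant is therefore $(-1)^{k-1}(k-1)!\operatorname{tr}(\theta T)^k$, plus a fixed combination of traces $\operatorname{tr}(\theta^{k_1}T\cdots\theta^{k_l}T)$ with $\sum k_i=k$ and some $k_i\ge2$.

Conjugate as in \eqref{lim}, and write $T=T_*+T'$, where $T_*$ comes from $A_*$. Then $T'=O(N^{-1/3})$. By \eqref{half}, the entries of $|\theta T_*|$ with $|\tau-\tau'|\le\delta$ have row and column sums at most $C\sqrt\delta+o(1)$. In particular the row sums of $|\theta T_*|$ and $|\theta T'|$ are bounded.

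By \eqref{decay}, a cyclic product of entries of $T_*$ decays exponentially in the mutual distances. So the traces that contain only $T_*$ are $O(N^{1-2k/3})$, which tends to zero for $k\ge2$. For $k=1$ this trace is removed by the centering. The traces that contain $T'$ and have some $k_i\ge2$ are $O(N^{-2/3})$.

The remaining traces are Riemann sums, to which (i) applies; the bound $C\sqrt\delta$ controls the terms with nearly equal times. By \eqref{norm}, the sum of $\psi_0^*(w)K(e)\psi_0(b)\,t(\vec e)$ over a cell equals the area of the cell in the coordinates $(t,y)$. Hence the $k$th cumulant converges to
\[
(-1)^{k-1}(k-1)!\int\prod_{i=1}^kf(\tau_i,\xi_i)\,\cK(\tau_i,\xi_i;\tau_{i+1},\xi_{i+1})\,d\tau_i\,d\xi_i ,
\]
with indices modulo $k$. This is the $k$th cumulant of the right side of \eqref{cur}. That variable has exponential moments, so it is determined by its cumulants. \qed

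\subsection{Proof of Theorem~\ref{th3}}\label{sec43}
Take a copy of $\Z$ for each $n$, with unit steps of weight $\alpha_n$, directed up for odd $n$ and down for even $n$. Join consecutive copies by horizontal steps of weight $1$. Then \eqref{schur} is the weight of a family of disjoint paths in this graph. Splitting each vertex into an edge gives the dimer model on a periodically weighted hexagonal lattice, and the new edges form the matching $M_*$ without walkers. Only $O(N)$ walkers can move, and a sufficiently high cutoff changes the law by $o(1)$. So we have a sequence of regions.

We verify (F). Let $L'$ be the tangent line at a point of the edge near $x_0$. By compactness, it also lies above the support of the limiting density and strictly above the limiting endpoints of $X_1$. The open half-planes above these lines cover the facet side near $x_0$. It is thus enough to show that $X_1\le NL'+o(N)$ at all times, with probability tending to one.

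Since the height function is Lipschitz, the convergence of its mean gives $k=o(N)$ and $d=o(N)$ such that $X_{k+1}\le NL'+d$ at all times, with probability tending to one. Condition on such a path $X_{k+1}$. The first $k$ walkers are then independent bridges conditioned to avoid each other and $X_{k+1}$. By the standard monotone coupling, they only go up if we raise $X_{k+1}$ to the line $NL'+d$, and raise the endpoints of $X_i$ to the line $NL'+d+(k+1-i)s$, where $s=C\sqrt{N/k}$.

Tilt the steps exponentially so that their mean over a period has the slope of $L'$; this does not change the bridges. Each bridge stays within $s/3$ of its line with probability at least $N^{-C}e^{-Ck}$. It deviates by $D\le N$ with probability at most $N^Ce^{-cD^2/N}$. So the conditional probability that $X_{\lfloor k/2\rfloor+1}$ ever exceeds $NL'+d+ks+D$ is at most
\[
2^k\big(N^Ce^{-cD^2/N}\big)^{k/2}\big(N^Ce^{Ck}\big)^k\le N^{-1},\qquad\text{for }D=C'\sqrt{N(k+\log N)} .
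\]
Replace $k$ by $\lfloor k/2\rfloor$ and repeat until $k=0$. The total increase of $d$ is $o(N)$, which proves (F).

The positions of the walkers at a given time are the occupied horizontal edges between two copies of $\Z$. For two such edges at the same time, $T_*=0$, because paths cannot return in time. A vertical curve between the two copies crosses one edge per period. So \eqref{norm} and Theorem~\ref{th2}(i) show that the rescaled correlation kernel at finitely many times converges, locally uniformly and up to conjugation, to $\cK$. The direction of $\tau$ is immaterial, since $\mathcal L$ is reversible.

To control the highest walkers, move the vertices of the contours in \eqref{main} to $a_N\pm N^{-1/3}$. With Lemma~\ref{rem}, this gives
\[
|T(e,e)|\le CN^{-1/3}e^{-c\xi}+Ce^{-cN}\qquad(0\le\xi\le cN^{2/3}).
\]
Above this range there are no walkers, with probability tending to one. Hence the convergence of the point processes implies that of their ordered points. \qed

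\section{Conclusion}\label{sec5}
We have shown that the double integral representation of the correlation kernel, known for the Schur process and other solvable cases, is a general property of dimer models near a regular edge without outliers. At the edge scale, the boundary conditions enter only through one analytic function $\Phi_N$, which fixes the position of the edge. The fluctuations around this position are those of the Airy line ensemble, for frozen and for gaseous facets.

The following problems remain.
\begin{enumerate}
\item We have not treated cusps, where the Pearcey kernel is expected, or outliers, which should produce zeros and poles of $e^{N\Phi_N}$ as in \cite{IS}.
\item For frozen facets we verified (F) only for the Schur process. For polygonal regions one would like to verify it in general, and to show that $\sx_N$ may be replaced by the limiting edge, as it may for lozenge tilings \cite{AH}.
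\item Our convergence concerns kernels, currents and finite dimensional distributions. Locally uniform convergence of individual level lines, proved in \cite{AH,CDF} for their models, needs a further tightness argument.
\end{enumerate}

\appendix
\section{Potentials}
For a potential $\phi$ and an edge $e=wb$, write $d\phi(e)=\phi(b)-\phi(w)$ and $\kappa(e)=-\log\nu(e)-d\phi(e)$. Since $p_e=\nu(e)g(b,w)$, \eqref{defpot} gives
\begin{equation}\label{kap}
\kappa(e)\ge0,\qquad p_e\le e^{-\kappa(e)},\qquad p_e\kappa(e)\le1 .
\end{equation}

\subsection{Monomer inequalities}
The following two inequalities hold in every finite bipartite graph with a perfect matching; see \cite{JSV} for the first. For an edge $e=wb'$, and for a set $X$ of $k$ black and $k$ white vertices,
\begin{equation}\label{jsv}
g(b,w)\,\nu(e)\,g(b',w')\le g(b,w'),\qquad \frac{Z(H\setminus X)}{Z(H)}\le\operatorname{per}\big(g(b,w)\big)_{b,w\in X}.
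\end{equation}

For the first, superpose $e$ with matchings of $H\setminus\{b,w\}$ and $H\setminus\{b',w'\}$. The result consists of doubled edges, some number $l$ of cycles, and a path from $b$ to $w'$. It arises in at most $2^l$ ways. It splits in exactly $2^l$ ways into matchings of $H$ and $H\setminus\{b,w'\}$.

For the second, superpose matchings of $H\setminus X$ and $H$, and exchange them along the path that starts at a fixed $b\in X$. This gives
\[
Z(H\setminus X)Z(H)\le\sum_{w\in X}Z(H\setminus\{b,w\})\,Z\big(H\setminus(X\setminus\{b,w\})\big),
\]
and we conclude by induction.

Give a step $w\to b$ the weight $\log g(b,w)$, and a step $b\to w$ along an edge the weight $\log\nu(wb)$. By \eqref{jsv} and $p_e\le1$, no closed chain has positive weight. So the largest weight of a chain ending at $v$ defines a potential.

In the rest of this appendix, $\phi$ is a potential on a set in which $H$ coincides with $G$.

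\begin{lemma}\label{expand}
Let $f$ be a Lipschitz function and $\beta\le1$. If the mean of $(\phi-f)_+$ over the vertices of a square of side $r$ is at most $\beta r$, then $\phi-f\le C\beta^{1/3}r+C$ on the concentric square of side $r/2$. The same holds for $f-\phi$. Here $r$ is large, and $C$ depends on the Lipschitz constant.
\end{lemma}

\begin{proof}
We show that, for every vertex $v$ and every $n\ge1$, at least $cn^2$ vertices within distance $Cn$ of $v$ have $\phi\ge\phi(v)-Cn$. Taking $n=\lceil c\beta^{1/3}r\rceil$ then gives the first statement. The second follows by exchanging the colors. By \eqref{defpot} we may assume that $v=w$ is white.

For a finite set $X$ of black vertices, let $X'$ be its set of neighbors. The difference $|X'|-|X|$ is the $\omega_0$-mass of the edges leaving $X\cup X'$. By the isoperimetric inequality it is at least $c|X|^{1/2}$. Given $M$, let $X_1$ consist of the partner of $w$, and let $X_{k+1}$ consist of the partners of $X_k'$. Then $|X_n|\ge cn^2$.

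Each $b\in X_n$ ends a simple path from $w$, of length less than $2n$, whose odd edges are in $M$. Flipping a given path shows that it has this property with probability at most $C^ng(b,w)\le C^ne^{\phi(b)-\phi(w)}$. There are at most $C^n$ paths. So, with positive probability, every $b\in X_n$ has $\phi(b)\ge\phi(w)-C'n$.
\end{proof}

\subsection{Partition functions in a box}
Put $\kappa_B(e)=-\log\nu(e)-B\cdot\vec e$. Let $Z_m$ and $g_m$ be the partition function and the monomer ratio on the torus $G/m\Z^2$ with weights $e^{-\kappa_B}$. Then
\begin{equation}\label{torus}
Z_m\le e^{m^2\cR(B)+Cm},\qquad g_m\le e^{C(1+|B|)} .
\end{equation}
Indeed, by Kasteleyn's formula \cite{KOS}, $Z_m$ is at most twice the largest of four products of $|P|$ over $m\times m$ grids in $\mathbb T_B$. Let $Q$ be a polynomial of degree $d$ in one variable. Factorizing it shows that the product of $|Q|$ over $m$ equally spaced points of a circle is at most $2^de^{m\langle\log|Q|\rangle}$. Applying this in each variable gives the first bound.

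For the second, average a potential on the torus over all translations. This gives a $\Z^2$-periodic potential $\phi$. The sum of $(\omega_0-p)\,d\phi$ over a cell vanishes. So \eqref{kap} shows that the sum of $\omega_0\kappa$ over a cell is at most $C(1+|B|)$. This bounds $d\phi$, and hence $g_m$.

Let $E_x$ be the set of edges with both ends in $x+[0,m)^2$. For a cost function $k$ on edges, let $Y_x(k)=\sum e^{-k(M')}$, where $k(M')=\sum_{e\in M'}k(e)$. The sum is over the matchings $M'\subset E_x$ that cover every vertex all of whose edges are in $E_x$. For any random such matching,
\begin{equation}\label{gibbs}
{\rm Ent}(M')-\mathbb E\,k(M')\le\log Y_x(k).
\end{equation}
These matchings are matchings of the torus with monomers in a fixed set of $O(m)$ vertices. By \eqref{jsv} and \eqref{torus},
\begin{equation}\label{free}
\log Y_x(\kappa_B)\le m^2\cR(B)+Cm(\log m+|B|).
\end{equation}

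For the cost $\kappa$ of a potential, $M_x=M\cap E_x$ nearly gives equality in \eqref{gibbs}:
\begin{equation}\label{opt}
\log Y_x(\kappa)\le{\rm Ent}(M_x)-\mathbb E\,\kappa(M_x)+Cm\log m .
\end{equation}
To prove this, use the gauge given by $\phi$. Near the box the weights are then $e^{-\kappa}\le1$, and $g\le1$. Fix a possible value $M'$ of $M_x$. From a matching with $M_x=M'$, delete the dimers that leave the box, and replace $M'$ by any matching counted in $Y_x$. The deletion does not decrease the weight, and the map is at most $C^m$-to-one. The result has monomers in a fixed set of $O(m)$ vertices. By \eqref{jsv},
\[
\mathbb P(M_x=M')\,e^{\kappa(M')}\,Y_x(\kappa)\le e^{Cm\log m}.
\]
Taking the mean of the logarithm gives \eqref{opt}.

\subsection{Duality between the potential and the current}
The height function of a fractional matching $\omega$ is defined on faces. It changes by $\mu_*(e)-\omega(e)$ at a positive crossing of $e$. In the periodic case its slope is an affine function of $j(\omega)$, namely a rotation of $j(\omega)-j_*$ by a right angle.

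Given a scale $r$, put $m=\lfloor\sqrt r\rfloor$. Interpolate piecewise linearly the values of $\phi$ on one $\Z^2$-orbit of vertices, and let $\bar\phi(x)$ be the average of the result over $x+[0,m)^2$. Average the height function of $p$ in the same way, and let $\bar j(x)$ be the current corresponding to its gradient. Then $\bar j$ is bounded and divergence free. Summation by parts gives
\begin{equation}\label{jbar}
m^{-2}\sum_{e\in E_x}p_e\vec e=\bar j(x)+O(1/m).
\end{equation}

\begin{lemma}\label{dual}
Suppose that $|\phi|\le Cr$ on a square of side $r$. On the concentric square of side $r/2$ we have $\sum|d\phi|\le Cr^2$, and hence $\sum|\phi-\bar\phi|\le Cmr^2$. Let $\chi\ge0$ be a fixed smooth function, dilated by $r$ and compactly supported in the smaller square. For every measurable field $B'$ with $|B'|\le|\nabla\bar\phi|+C$,
\begin{equation}\label{dualin}
\int\chi\,\big[\cR(\nabla\bar\phi)-\cR(B')-\bar j\cdot(\nabla\bar\phi-B')\big]\,dx\le Cr^{3/2}\log r .
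\end{equation}
\end{lemma}

\begin{proof}
The flow $p-\omega_0$ is divergence free. So, for any smooth cutoff $\chi$ on the scale $r$,
\begin{equation}\label{parts}
\sum_e\chi(w)(p_e-\omega_0(e))\,d\phi(e)=-\sum_e(p_e-\omega_0(e))\,\phi(b)\,d\chi(e).
\end{equation}
The right side is $O(r^2)$. With \eqref{kap} this gives $\sum\chi\omega_0\kappa\le Cr^2$, and so the bound on $\sum|d\phi|$.

Fix $x$ and put $B=\nabla\bar\phi(x)$. We bound $\log Y_x(\kappa)$ from below by \eqref{gibbs} for the restriction of $\mu_B$, using the subadditivity of entropy. We bound it from above by \eqref{opt}, followed by \eqref{gibbs} and \eqref{free} for $\kappa_{B'}$. Up to an error $Cm(\log m+|B|+|B'|)$, this gives
\begin{equation}\label{loc}
m^2\cR(B)+\sum_{E_x}\mu_B(e)(d\phi(e)-B\cdot\vec e)\le m^2\cR(B')+\sum_{E_x}p_e(d\phi(e)-B'\cdot\vec e).
\end{equation}

Put $j_0=j(\omega_0)$. The periodic flow $\mu_B-\omega_0$ is a combination, with bounded coefficients, of finitely many closed paths in $G/\Z^2$. Telescoping along their translates shows that
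\[
\sum_{E_x}(\mu_B-\omega_0)\,d\phi=m^2(\nabla\cR(B)-j_0)\cdot\nabla\bar\phi(x),
\]
up to $C$ times the sum of $|d\phi|$ near the boundary of the box. Subtract $\sum_{E_x}\omega_0\,d\phi$ from both sides of \eqref{loc}, and use \eqref{jbar}. Up to the errors mentioned, divided by $m^2$, we get
\[
\cR(B)-j_0\cdot B\le\cR(B')-\bar j\cdot B'+m^{-2}\sum_{E_x}(p-\omega_0)\,d\phi .
\]

Integrate this against $\chi$. The errors contribute $O(r^2m^{-1}\log m)$. The last term gives the left side of \eqref{parts}, up to $O(mr+r^2/m)$. On the right side of \eqref{parts} we may replace $\phi\nabla\chi$ by $\bar\phi\nabla\chi$ and use \eqref{jbar}, with errors of the same order. The result is
\[
-\int\bar\phi\,(\bar j-j_0)\cdot\nabla\chi=\int\chi\,(\bar j-j_0)\cdot\nabla\bar\phi ,
\]
and \eqref{dualin} follows.
\end{proof}

\section{Proof of Proposition~\ref{pot}}
\subsection{Proof of (a) and (b)}
\emph{Boundedness.} The height function of $p$, rescaled and suitably normalized, converges uniformly to a function $u$. By \eqref{norm} and \eqref{AB}, near $0$ we have $u=\frac1\pi\Im\Theta(z(x);x)$, where $\Im z(x)\ge0$. So $u=0$ on the facet side, and $u\approx\frac2{3\pi}|\eta|^{3/2}$ on the liquid side. The slopes $\frac1\pi\Im\ell(z)$ with $\Im z>0$ correspond to interior points of $\cN$. They include the slopes of $\ep(-y\pm\theta t)$ for small $\theta$ and $\ep$.

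Consider the tent $\ep(\delta-y-\theta|t|)$. It exceeds $u$ near $0$. On a circle of radius much smaller than $\theta$, it is less than $u$ if $\delta$ and $\ep$ are small. Its two affine pieces are the limits of height functions of strictly positive periodic fractional matchings. Inside the circle, take the minimum of these two height functions, and then the maximum with the height function of $p$. This is the height function of a fractional matching $\omega$ which equals $p$ near the circle and is at least $c$ near $0$.

As $\sum(\omega-p)\,d\phi_N=0$, \eqref{kap} gives $\sum\omega\kappa\le CN^2$. Hence $\sum|d\phi_N|\le CN^2$ near $0$. By Poincar\'e's inequality and Lemma~\ref{expand} (whose proof gives the bound $C\beta r$ when $\beta\ge1$), the oscillation of $\phi_N$ near $0$ is $O(N)$. Inside a gaseous facet the same argument works with a flat pyramid in place of the tent, since $j_*\in\inn\cN$. So in case (G) the oscillation is $O(N)$ near both closed tangent segments.

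\emph{Identification of the limit.} Normalize $\phi_N$ so that $\phi_N-S_N$ has mean zero on a fixed disc on the liquid side. By the bound on $\sum|d\phi_N|$, every subsequence has a further one along which $\phi_N/N$ and $\bar\phi_N/N$ converge in $L^1$ to a bounded function $\Sigma$.

Write the limiting current locally as $j(x)=\nabla\cR(B'(x))$ with $B'$ continuous. Near $0$ we take $B'=\nabla S$. Put
\[
D_x(B)=\cR(B)-\cR(B'(x))-j(x)\cdot(B-B'(x))\ge0 .
\]
Since $\bar j$ converges weakly to $j$,
\[
\int\chi(\bar j-j)\cdot\nabla\bar\phi_N=-\int\bar\phi_N(\bar j-j)\cdot\nabla\chi=o(N^2).
\]
So Lemma~\ref{dual} shows that $D_x(\nabla\bar\phi_N(Nx))\to0$ locally in $L^1$. This has three consequences.
\begin{itemize}
\item On the liquid side, $D_x(B)\ge c\min(|B-B'|^2,|B-B'|)$ locally uniformly. Hence $\Sigma=S$ there.
\item Inside the facet, $D_x$ is a fixed convex function that vanishes exactly on $O$. By Jensen's inequality, $\nabla\Sigma\in O$ there.
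\item By \eqref{AB}, $j_*-cv\in\inn\cN$ for $v=(1,\pm\theta)$. So $j(x)-cv\in\cN$ near $0$, and $D_x(B)\ge-c\,B\cdot v-C$. Hence $\partial_v\Sigma\ge-C$ in a full neighborhood of $0$.
\end{itemize}
From a point with $\eta>0$ one reaches the liquid side within distance $C\eta$, both forward along $(1,-\theta)$ and backward along $(1,\theta)$. Therefore $|\Sigma-S|\le C\max(\eta,0)$. Lemma~\ref{expand} turns this into the uniform bound (a).

By \eqref{mono}, $\Sigma\le\Theta_a$ on the past ray of $L_a$, as long as this ray stays in the part of the facet considered above. These rays are disjoint and depend continuously on $a$. So Lemma~\ref{expand} also gives the first bound in (b). In case (F), we take for $\Delta$ any small disc on the past ray near $0$.

In case (G), let $x_1$ be the other end of the past tangent segment, and let $x_2$ be its midpoint. Then $\Sigma(x_2)\le0$. The argument for (a) applies at $x_1$. It shows that, along the edge near $x_1$, the function $\Sigma$ is a fixed smooth function plus a constant. Its derivative at $x_1$ is $B_1\cdot v$, where $v$ is the tangent direction there and $B_1$ is the unique minimizer of $B\cdot v$ on $O$. This derivative is not zero. Otherwise $B_1=0$, so $v$ would be parallel to $L_0$, contrary to transversality.

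For $x'$ on the edge near $x_1$, the segment from $x'$ to $x_2$ lies in the facet. The support function of $O$ is smooth, and it vanishes with its gradient at $x_1-x_2$. Hence
\[
\Sigma(x')\le\max_{B\in O}B\cdot(x'-x_2)\le C|x'-x_1|^2 .
\]
On one side of $x_1$ we have $\Sigma(x')\ge\Sigma(x_1)+c|x'-x_1|$. It follows that $\Sigma(x_1)\le-c$, with $c$ independent of the subsequence. Since $\nabla\Sigma\in O$ is bounded, we can take for $\Delta$ a small disc on the segment near $x_1$. Lemma~\ref{expand} completes the proof of (b).

\subsection{Proof of (c)}
We use harmonic approximation on a decreasing sequence of scales. This is a classical scheme \cite{Ev}; a multiscale argument for the height function of lozenge tilings is given in \cite{Ag}.

Let $\phi$ be a potential on a square $Q_r$ of side $r$, centered at the origin for convenience. Let $B$ lie in a fixed compact set of liquid points. Denote by $\ep(r,B)$ the standard deviation of $\phi(v)-B\cdot v$ over the vertices of $Q_r$, divided by $r$. Put $\beta=\ep(r,B)+r^{-1/12}$. We claim that there is a fixed $\theta\in(0,1)$ such that, if $\beta$ is small,
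\begin{equation}\label{step}
\ep(\theta r,\tilde B)\le\beta/2\qquad\text{for some $\tilde B$ with }|\tilde B-B|\le C\beta .
\end{equation}

Subtract the mean of $\phi(v)-B\cdot v$ from $\phi$. By Lemma~\ref{expand}, $|\phi|\le Cr$ on $Q_{r/2}$, so Lemma~\ref{dual} applies. Put
\[
\sigma(x)=\bar\phi(rx)/r-B\cdot x,\qquad q=\nabla\sigma,\qquad J(x)=\bar j(rx)-\nabla\cR(B),
\]
and $\cR_0(q)=\cR(B+q)-\cR(B)-\nabla\cR(B)\cdot q$. The norms and integrals below are taken over successively smaller fixed squares. The function $\sigma$ is bounded. The root mean square of $(\phi-\bar\phi)/r$ is $O(r^{-1/4})$, so $\|\sigma\|_2\le C\beta$.

Let $\cE(x)\ge0$ be the maximum of $\cR_0(q)-\cR_0(q')-J\cdot(q-q')$ over all $q'$ with $|q'|\le1$ or $q'=q$. By \eqref{dualin}, $\int\cE\le r^{-1/3}\le\beta^4$. Put $\Psi=\min(|q|^2,|q|)$. Since $\cR_0(q)\ge c\Psi$, the choice $q'=cJ$ gives
\[
c\Psi+c|J|^2\le J\cdot\nabla\sigma+\cE .
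\]
Multiply by the square of a cutoff function and integrate. As $J$ is divergence free, we obtain $\int\Psi\le C\beta^2$.

Let $\mathsf H$ be the Hessian of $\cR$ at $B$. We have
\[
|J-\mathsf Hq|\le C\big(\Psi+\cE^{1/2}\big).
\]
For small $q$ this follows from the choice $q'=q+c(J-\nabla\cR_0(q))$. For other $q$ it follows from the boundedness of $J$. Thus $\operatorname{div}(\mathsf H\nabla\sigma)$ is the divergence of a field of $L^1$ norm at most $C\beta^2$.

Convolving this field with the gradient of the fundamental solution, we write $\sigma=\sigma_0+\sigma_1$, where $\operatorname{div}(\mathsf H\nabla\sigma_0)=0$ and $\|\sigma_1\|_{3/2}\le C\beta^2$. On a smaller square $\|\sigma_0\|_{C^2}\le C\beta$. There $\sigma_1$ is bounded, so $\|\sigma_1\|_2\le C\beta^{3/2}$. With $\tilde B=B+\nabla\sigma_0(0)$ we get
\[
\ep(\theta r,\tilde B)\le C\theta\beta+C_\theta\,\beta^{3/2},
\]
which proves \eqref{step}.

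Now apply this to $\tilde\phi$, in squares centered at any vertex $v$ near the given point. Start from $r_0=\delta N$ and $B_0=\nabla S(v/N)$, so that $\ep(r_0,B_0)\le C\delta+o(1)$. Iterate \eqref{step} along the scales $r_k=\theta^kr_0$, down to a large constant $r_{\min}$. The sum of all the values of $\beta$ is at most $C(\delta+r_{\min}^{-1/12})+o(1)$. So all $|B_k-B_0|$ and all $\ep(r_k,B_k)$ are as small as we wish. Lemma~\ref{expand}, at a scale $r_k$ comparable to $\max(|v-v'|,r_{\min})$, gives \eqref{lip}.

\subsection{Proof of (d)}
Let $B\in\inn O$. Since $\mu_*$ has no entropy, $M_*$ has weight $e^{m^2\cR(B)}$ on the torus $G/m\Z^2$. The function $\log|P|$ is analytic on $\mathbb T_B$, so its Riemann sums converge exponentially fast. Kasteleyn's formula then gives $Z_m\le3e^{m^2\cR(B)}$ for large $m$.

Embed $U$ in such a torus, and complete each matching of $U\setminus\{b,w\}$ by $M_*$. This gives
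\[
|K_U^{-1}(b,w)|\le\frac{Z(U\setminus\{b,w\})}{Z(U)}\le3\,g_m(b,w)\,e^{B\cdot(b-w)} .
\]
By \eqref{torus}, (d) holds with $C_B=3e^{C(1+|B|)}$. It extends to $B\in\partial O$ by continuity. \qed

\begin{thebibliography}{99}
\bibitem{Ag} A. Aggarwal, Universality for lozenge tiling local statistics, Ann. of Math. 198 (2023); arXiv:1907.09991.
\bibitem{AH} A. Aggarwal and J. Huang, Edge statistics for lozenge tilings of polygons, II: Airy line ensemble, arXiv:2108.12874.
\bibitem{ADPZ} K. Astala, E. Duse, I. Prause and X. Zhong, Dimer models and conformal structures, arXiv:2004.02616.
\bibitem{BCJ} V. Beffara, S. Chhita and K. Johansson, Airy point process at the liquid-gas boundary, Ann. Probab. 46 (2018).
\bibitem{BB} T. Berggren and A. Borodin, Geometry of the doubly periodic Aztec dimer model, arXiv:2306.07482.
\bibitem{BBG} T. Berggren, A. Borodin and T. George, Dimer models on astroidal zig-zag graphs, arXiv:2605.03896.
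\bibitem{CDF} S. Chhita, D. Dauvergne and T. Finn, The Airy line ensemble at the rough-smooth boundary, arXiv:2602.24063.
\bibitem{CJ} S. Chhita and K. Johansson, Domino statistics of the two-periodic Aztec diamond, Adv. Math. 294 (2016).
\bibitem{CKP} H. Cohn, R. Kenyon and J. Propp, A variational principle for domino tilings, J. Amer. Math. Soc. 14 (2001).
\bibitem{CH} I. Corwin and A. Hammond, Brownian Gibbs property for Airy line ensembles, Invent. Math. 195 (2014).
\bibitem{DM} E. Duse and A. Metcalfe, Universal edge fluctuations of discrete interlaced particle systems, Ann. Math. Blaise Pascal 25 (2018).
\bibitem{Ev} L. C. Evans, Quasiconvexity and partial regularity in the calculus of variations, Arch. Rational Mech. Anal. 95 (1986).
\bibitem{FS} P. L. Ferrari and H. Spohn, Step fluctuations for a faceted crystal, J. Stat. Phys. 113 (2003).
\bibitem{H20} J. Huang, Edge universality for nonintersecting Brownian bridges, arXiv:2011.01752.
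\bibitem{H26} J. Huang, Height fluctuation for lozenge tilings of polygons, arXiv:2609.04789.
\bibitem{IS} T. Imamura and T. Sasamoto, Correlation function of the Schur process with a fixed final partition, arXiv:0804.4106.
\bibitem{JSV} M. Jerrum, A. Sinclair and E. Vigoda, A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries, J. ACM 51 (2004).
\bibitem{J03} K. Johansson, Discrete polynuclear growth and determinantal processes, Comm. Math. Phys. 242 (2003).
\bibitem{J05} K. Johansson, The arctic circle boundary and the Airy process, Ann. Probab. 33 (2005).
\bibitem{Ke} R. Kenyon, Local statistics of lattice dimers, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).
\bibitem{KO} R. Kenyon and A. Okounkov, Limit shapes and the complex Burgers equation, Acta Math. 199 (2007).
\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield, Dimers and amoebae, Ann. of Math. 163 (2006).
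\bibitem{Mi} G. Mikhalkin, Real algebraic curves, the moment map and amoebas, Ann. of Math. 151 (2000).
\bibitem{OR} A. Okounkov and N. Reshetikhin, Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram, J. Amer. Math. Soc. 16 (2003).
\bibitem{Pe} L. Petrov, Asymptotics of random lozenge tilings via Gelfand--Tsetlin schemes, Probab. Theory Related Fields 160 (2014).
\bibitem{PS} M. Pr\"ahofer and H. Spohn, Scale invariance of the PNG droplet and the Airy process, J. Stat. Phys. 108 (2002).
\end{thebibliography}
\end{document}
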